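\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\su}{\mathsf u}
\newcommand{\sU}{\mathsf U}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{Self-similar extinction for fractional fast diffusion beyond the Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how radially nonincreasing solutions of the fractional fast diffusion equation vanish above the Sobolev exponent. For every order $0<\theta<1$ and every dimension $d>2\theta$, the equation has a self-similar solution of the second kind with finite mass, unique in this class up to symmetries. After multiplication by an explicit boundary factor, it describes every bounded radially nonincreasing solution in a ball, uniformly in relative error. The same holds for solutions of finite mass in the whole space. Solutions concentrate at the origin and their extinction rates are anomalous. The main tool is a Sturm principle for the fractional equation, which holds for averages over equilibrium measures of balls.
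\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the behaviour near extinction of nonnegative solutions to
\begin{equation}\label{CDP}\tag{{\sf CDP}}
\left\{\begin{aligned}
\partial_tu^{q-1}+(-\Delta)^\theta u&=0&&\text{in }\Omega\times(0,\infty),\\
u&=0&&\text{in }(\R^d\setminus\Omega)\times(0,\infty),\\
u(\cdot,0)&=u^0&&\text{in }\Omega,
\end{aligned}\right.
\end{equation}
where $0<\theta<1$, $d>2\theta$, $q>2$, and $\Omega$ is the unit ball or $\R^d$.

On a bounded domain, solutions vanish at a finite time $t_*$. If $q$ is below the Sobolev exponent $2^*_\theta=2d/(d-2\theta)$, then
\begin{equation}\label{sub}
\|u(t)\|_{L^q}\asymp(t_*-t)^{1/(q-2)},
\end{equation}
and $(t_*-t)^{-1/(q-2)}u(t)$ converges to a solution of the fractional Lane--Emden equation \cite{AS,BII}. The scheme of Hivert and Salin \cite{HS} is designed to reproduce this behaviour, and their algorithm for $t_*$ relies on \eqref{sub}. The proof of \eqref{sub} uses the Poincar\'e--Sobolev inequality, so it gives no information when $q>2^*_\theta$. In that range bounded solutions still vanish, but the Lane--Emden equation has no bounded positive solution in a ball \cite{RS}.

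We find the law that replaces \eqref{sub} for all $q>2^*_\theta$ and all bounded radially nonincreasing data. The solution concentrates at the origin on a scale $(t_*-t)^\beta$. At that scale it has a universal profile, and away from the origin it is proportional to the Green function. The exponent $\beta$ is \emph{anomalous}: it is selected by a nonlinear eigenvalue problem, and not by scaling or by a conservation law.

For $\theta=1$, radial problems of this kind are treated by phase-plane analysis and by counting intersections of solutions. For $\theta<1$ the profile solves no differential equation, and jumps can create new intersections. We recover an intersection principle by averaging the potential of $u^{q-1}$ over the equilibrium measures of concentric balls. Suitably ordered averages cross at most once at all later times (Proposition~\ref{sturm}). This principle is used both to construct the profile and to prove convergence.

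\textit{Related work.~}For $\theta=1$, the anomalous solutions were found formally by King \cite{K} and constructed by Peletier and Zhang \cite{PZ}. Galaktionov and Peletier \cite{GP} proved that they attract radial solutions in $\R^d$. This is the closest earlier result, and the idea of trapping a solution between two self-similar ones comes from it. The survey \cite{BF} discusses the Dirichlet problem for $\theta=1$, and \cite{JX,SWZ} treat the critical exponent. For $\theta<1$, well-posedness and extinction are established in \cite{PQRV,BII,AS}, the singular separable solution is studied in \cite{VV}, and sharp rates of convergence to separable solutions are obtained in \cite{KY}. To our knowledge, neither the existence of an anomalous solution nor an extinction profile was known for $\theta<1$ and $q>2^*_\theta$.

Several ingredients are borrowed. Working with potentials goes back, for these equations, to \cite{BV}. Formula \eqref{fact} is a form of the Wiener--Hopf factorization of the radial fractional Laplacian, see \cite{KP}. Lemma~\ref{fronts} is a spreading estimate in the manner of \cite{AW}, and it plays the role of the counter-propagation condition of \cite{FZ}.

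\textit{Outline.~}The results are stated in Section~\ref{S2}. Section~\ref{S3} collects a priori estimates. Section~\ref{S4} proves the Sturm principle, and Section~\ref{S5} deduces a rigidity property of blow-up limits. The self-similar solution is constructed in Section~\ref{S6}. Section~\ref{S7} proves convergence, first in $\R^d$ and then in the ball.

\section{Presentation of the main results}\label{S2}

\subsection{Notation}
From now on $q>2^*_\theta$. We set
\[
A=(-\Delta)^\theta,\quad N=d-2\theta,\quad p=q-1,\quad m=\frac1p,\quad \omega=\frac p{p-1},\quad\gamma=\frac{2\theta}{p-1}.
\]
The assumption on $q$ is equivalent to each of $Np>d+2\theta$, $\gamma<N/2$ and $\gamma<d/q$. A function is called \emph{decreasing} if it is nonnegative, radial, and nonincreasing in $|x|$. We write $\jb x=(1+|x|^2)^{1/2}$. The letters $c,C$ denote positive constants that may change from line to line.

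\subsection{The self-similar solution}
Given $\beta\in\R$ and a profile $f$, put $\alpha=(1-2\theta\beta)/(q-2)$ and
\[
\su_{T,\lambda}(x,t)=\lambda^{-\gamma}(T-t)^\alpha f\Big(\frac{x}{\lambda(T-t)^\beta}\Big),\qquad t<T,\quad\lambda>0.
\]

\begin{thm}[Existence and uniqueness]\label{T1}
There is exactly one pair $(\beta,f)$, with $f$ decreasing, $\|f\|_\infty=1$ and $f^{q-1}\in L^1(\R^d)$, such that $\su_{1,1}$ solves \eqref{CDP} in $\R^d\times(0,1)$. It satisfies
\[
0<\beta<\frac1{2\theta},\qquad f\in C^\infty(\R^d),\qquad\lim_{|y|\to\infty}|y|^{d-2\theta}f(y)\in(0,\infty).
\]
\end{thm}

\subsection{Extinction asymptotics}
If $\Omega=\R^d$, let $\chi\equiv1$. If $\Omega$ is the unit ball, let
\[
\chi(x)=\mathcal I\big(|x|^{-2}-1\big),\qquad\mathcal I(r)=c\int_0^r\tau^{\theta-1}(1+\tau)^{-d/2}\dd\tau,\qquad \mathcal I(\infty)=1.
\]
Then $\chi(x)|x|^{-N}$ is a multiple of the Green function of $\Omega$ with pole at $0$.

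\begin{thm}[Convergence in relative error]\label{T2}
Let $\Omega$ be the unit ball or $\R^d$. Let $u^0\not\equiv0$ be bounded and decreasing, with $(u^0)^{q-1}\in L^1(\Omega)$. Let $u$ solve \eqref{CDP}, with extinction time $t_*$. Then there is $\lambda>0$ such that
\[
\lim_{t\uparrow t_*}\ \sup_{x\in\Omega}\left|\frac{u(x,t)}{\chi(x)\,\su_{t_*,\lambda}(x,t)}-1\right|=0.
\]
\end{thm}

Evaluating and integrating the self-similar solution gives the following rates.

\begin{cor}
Under these assumptions there are $C_1,C_2,C_3>0$ such that, as $t\uparrow t_*$,
\begin{gather*}
\|u(t)\|_{L^q}\sim C_1(t_*-t)^{\frac1{q-2}+\beta(\frac dq-\gamma)},\qquad
\|u(t)\|_{L^\infty}\sim C_2(t_*-t)^{\frac1{q-2}-\beta\gamma},\\
u(x,t)\sim C_3(t_*-t)^{\alpha+\beta N}\chi(x)|x|^{-N}\qquad\text{for }x\in\Omega\setminus\{0\}.
\end{gather*}
\end{cor}

These results include the setting of \cite{HS}, namely an interval, when $\theta<1/2$ and $q>2/(1-2\theta)$. There $(t_*-t)^{-1/(q-2)}u(t)$ tends to zero in $L^q$ and is unbounded in $L^\infty$. In particular, the lower bound used in the bisection method of \cite{HS} fails for the continuous problem in this range. We do not treat nonradial data or other domains, and we do not compute $\beta$.

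\section{Potentials and a priori estimates}\label{S3}

Let $I\rho=c_{d,\theta}|x|^{-N}*\rho$ be the inverse of $A$ in $\R^d$, and let $G$ be the Green operator of $\Omega$. To a solution $u$ we associate
\[
\rho=u^p,\qquad U=G\rho,\qquad \M(t)=c_{d,\theta}\int\rho(x,t)\dd x.
\]
We call $U$ its \emph{potential}. All data are nonnegative, with $\rho^0\in L^1\cap L^\infty$.

\subsection{Known facts}
We use the following three facts.

\smallskip\noindent(F1) \cite{PQRV,BII,AS} The solution exists, is unique and bounded, and is the limit of the implicit Euler scheme. It has a finite extinction time $T$, and
\begin{equation}\label{pot}
U(x,t)=\int_t^\infty u(x,\tau)\dd\tau,\qquad U_t=-(AU)^m\quad\text{in }\Omega.
\end{equation}
Decreasing data give decreasing solutions. Indeed, each Euler step minimizes a strictly convex functional which does not increase under symmetric rearrangement.

\smallskip\noindent(F2) \cite{PQRV,BII,AS} The function $t^{-1/(p-1)}u(x,t)$ is nonincreasing in $t$. Hence, for $0<h<t$,
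\begin{equation}\label{BC}
\Big(1+\frac ht\Big)^{-\frac1{p-1}}\frac{U(t)-U(t+h)}h\le u(t)\le\Big(1-\frac ht\Big)^{-\frac1{p-1}}\frac{U(t-h)-U(t)}h.
\end{equation}
In particular $u\ge cU/(T-t)>0$ in $\Omega$ for $0<t_0\le t<T$, with $c=c(t_0/T)$.

\smallskip\noindent(F3) Let $B_2(x_0)\subset\Omega$. Suppose that, for $t\in[t_0-1,t_0]$, one has $\Lambda^{-1}\le u\le\Lambda$ in $B_2(x_0)$ and $\int u\jb{x-x_0}^{-d-2\theta}\dd x\le\Lambda$. Then all $x$-derivatives of $u$ are continuous in $B_1(x_0)\times[t_0-\frac12,t_0]$, with bounds depending on the solution only through $\Lambda$. This is the standard interior regularity for the locally uniformly parabolic equation $u_t+mu^{1-p}Au=0$. It follows from the H\"older estimates of \cite{CD} and the Schauder estimates of \cite{MP}, by the bootstrap used in \cite{BFR,VPQR}. In particular, $u$ and $U$ are smooth in $x\in\Omega$ for $0<t<T$.

\subsection{Comparison and bounds}
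Equation \eqref{pot} is invariant under $U\mapsto\kappa^{-\omega}U(x,\kappa t)$ and under the dilations
\[
U_\mu(x,t)=\mu^\gamma U(\mu x,t).
\]
Since $A|x|^{-\gamma}$ is a positive multiple of $|x|^{-\gamma p}$, it also has singular solutions
\[
S_T(x,t)=c_S(T-t)_+^\omega|x|^{-\gamma}.
\]

\begin{lem}\label{comp}
Let each of $U_1,U_2$ be a potential in $\R^d$ or a singular solution, and let $b=c_1+c_2|x|^{-N}$ with $c_1,c_2\ge0$. If $U_1\le U_2+b$ at time $t_0$, then this holds at all later times. The same is true if one of the two is a potential in a ball, provided that the inequality holds outside the ball at all later times.
\end{lem}

\begin{proof}
We have $Ab=0$ away from the origin. At a positive maximum of $U_1-U_2-b-\eps(t-t_0)$ one has $AU_1\ge AU_2$. Thus $\partial_tU_1\le\partial_tU_2$ there, which is impossible.
\end{proof}

\begin{lem}\label{bounds}
A decreasing solution with extinction time $T$ satisfies
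\begin{equation}\label{univ}
u\le\frac{CS_T}{T-t},\qquad U\le CS_T,\qquad U\le C\M(t)|x|^{-N},
\end{equation}
with $C=C(d,\theta,q)$. If $\Omega=\R^d$, then, locally uniformly for $t\in(0,T)$,
\begin{equation}\label{tail}
u\asymp\jb x^{-N},\qquad|\nabla^ku|\le C_k\jb x^{-N-k}.
\end{equation}
In that case $\M$ is locally Lipschitz on $(0,\infty)$. As $|x|\to\infty$, one has $|x|^NU\to\M(t)$, and $|x|^Nu\to|\M'(t)|$ whenever $\M'(t)$ exists.
\end{lem}

\begin{proof}
Let $\Phi$ be the first eigenfunction of $B_r\subset\Omega$, with $\int\Phi=1$. Then $A\Phi\le Cr^{-2\theta}\Phi$ in $\R^d$. By Jensen's inequality, $y=\int\rho\Phi$ satisfies $y'\ge-Cr^{-2\theta}y^m$. Hence $\rho(r,t)\le y(t)\le C\big((T-t)r^{-2\theta}\big)^\omega$. This gives the first bound in \eqref{univ}, and the second follows by integration in time.

The third bound and the limit of $|x|^NU$ hold for the potential of any decreasing integrable function. With \eqref{BC}, they give the two-sided bound on $u$, the Lipschitz property, and the limit of $|x|^Nu$. For the derivatives, apply (F3) after rescaling a cylinder of radius $|x|/4$ and duration $|x|^{2\theta}u^{p-1}$.
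\end{proof}

\subsection{Blow-up limits}
Given $t_j\uparrow T$ and $\ell_j>0$, put
\[
U^j(y,\tau)=(T-t_j)^{-\omega}\ell_j^\gamma\,U\big(\ell_jy,\ t_j+(T-t_j)\tau\big),\qquad u^j=-\partial_\tau U^j.
\]
We say that $(t_j,\ell_j)$ is \emph{tight} for $u$ if $U^j(y,0)\le C\jb y^{-N}$ and, when $\Omega$ is a ball, $\ell_j\to0$.

\begin{lem}\label{limits}
Let $u$ be decreasing and let $(t_j,\ell_j)$ be tight. A subsequence of $u^j$ converges to a decreasing solution $u^\infty$ in $\R^d\times(0,\infty)$, which is nonincreasing in time and has extinction time $1$. For $0<\tau<1$, both $u^j(\tau)$ and $U^j(\tau)$ converge in $C^\infty_{\rm loc}$, and $u^j(\tau)\le C_\tau\jb y^{-N}$. If the mass $\M_\infty$ of $u^\infty$ is differentiable at $\tau$, then
\begin{equation}\label{tailj}
\limsup_{j,|y|\to\infty}|y|^Nu^j(y,\tau)\le|\M_\infty'(\tau)|.
\end{equation}
If $\Omega=\R^d$, the limit exists and equality holds.
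\end{lem}

\begin{proof}
The bound on $u^j$ follows from \eqref{BC}. By Helly's theorem and dominated convergence, a subsequence of $\rho^j(\tau_0)$ converges in $L^1$ for each $\tau_0\in\{\frac12,\frac13,\dots\}$, and the potentials converge uniformly. By Lemma~\ref{comp}, $U^j$ converges uniformly on $[\tau_0,\infty)$ to the potential of a solution in $\R^d$. This solution is nonincreasing in time, by (F2).

If $U^\infty(\tau_1)=0$ for some $\tau_1<1$, then $U^j(\tau_1)\le S_{T'}(\tau_1)$ for some $T'<1$ and large $j$. This contradicts the fact that $U^j$ has extinction time $1$. So $u^j$ is locally bounded below for $\tau<1$, and (F3) gives smooth convergence.

Since $Np>d$, we have $|y|^NI\rho^j\to\M_\infty$ as $j,|y|\to\infty$. The same argument applies to $|\rho^j(\tau-h)-\rho^j(\tau)|$, whose limit is $\rho^\infty(\tau-h)-\rho^\infty(\tau)$. The last two claims follow from \eqref{BC} and $G\le I$, on letting $h\to0$.
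\end{proof}

\section{A Sturm principle}\label{S4}

\subsection{Equilibrium averages}
For a radial function $\psi$ define
\begin{equation}\label{avg}
\bar\psi(R)=c\int_{B_1}\frac{\psi(Rx)\dd x}{(1-|x|^2)^\theta}=c'R^{-N}\int_0^R\frac{\psi(r)\,r^{d-1}\dd r}{(R^2-r^2)^\theta},
\end{equation}
normalized so that $\bar1=1$. Let $\Delta_n=\partial_R^2+(N+1)R^{-1}\partial_R$ be the radial Laplacian in dimension $n=N+2$. Then
\begin{equation}\label{fact}
A\psi(r)=c\int_r^\infty(-\Delta_n\bar\psi)(R)\,(R^2-r^2)^{-\theta}R\dd R.
\end{equation}
To check this, take $\psi=r^{-k}$ with $0<\operatorname{Re}k<N$. Then
\begin{equation}\label{mult}
\bar\psi=c\,\frac{\Gamma(\frac{d-k}2)}{\Gamma(\frac{n-k}2)}R^{-k},
\end{equation}
and both sides of \eqref{fact} are constant multiples of
\[
\frac{\Gamma(\frac{k+2\theta}2)\Gamma(\frac{d-k}2)}{\Gamma(\frac k2)\Gamma(\frac{N-k}2)}\,r^{-k-2\theta}.
\]
The general case follows by Mellin inversion and approximation.

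We attach to $\psi$ the two functions
\[
P_\psi=-R\bar\psi',\qquad E_\psi=N\bar\psi+R\bar\psi'=R^{1-N}(R^N\bar\psi)'.
\]
They satisfy $P_\psi+E_\psi=N\bar\psi$, $(R^NP_\psi)'=-R^{N+1}\Delta_n\bar\psi$ and $E_\psi'=R\Delta_n\bar\psi$. Abel inversion of \eqref{avg} gives
\begin{equation}\label{inv}
\psi(r)=c\,r^{2-d}\int_0^rE_\psi(R)(r^2-R^2)^{\theta-1}R^{N-1}\dd R.
\end{equation}
For $U=I\rho$, Abel inversion of \eqref{fact} gives
\begin{equation}\label{EP}
\begin{gathered}
E_U(R)=c\int_R^\infty\rho(r)(r^2-R^2)^{\theta-1}r\dd r,\qquad (R^NP_U)'=R^{N+1}\rho^\sharp,\qquad E_U'=-R\rho^\sharp,\\
\rho^\sharp(R)=c\int_R^\infty(r^2-R^2)^{\theta-1}\,(-\mathrm d\rho(r)).
\end{gathered}
\end{equation}
So $E_U$ is a positive functional of $\rho$, and $P_U$ is a positive functional of $-\mathrm d\rho$. By \eqref{tail}, a decreasing solution in $\R^d$ satisfies
\begin{equation}\label{size}
P_U\asymp R^2\jb R^{-N-2},\qquad E_U\asymp\jb R^{2\theta-Np},\qquad\rho^\sharp\le C\jb R^{2\theta-2-Np},
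\end{equation}
locally uniformly for $t\in(0,T)$.

In the ball, $G\rho=I\rho-I\nu$, where $\nu\ge0$ is supported outside the ball and $\int\nu\le\int\rho$. The function $I\nu$ is radial and subharmonic in the ball. Together with \eqref{avg} and \eqref{EP}, this shows that $U=G\rho$ satisfies
\begin{equation}\label{ball}
E_U\le E_{I\rho},\qquad P_U\ge P_{I\rho}\ \text{ for }R<1,\qquad E_U\le0\ \text{ for }R>1.
\end{equation}
For such potentials the radius $R=1$ is ignored in what follows.

\subsection{The contact lemma}
The difference $\psi$ of two potentials satisfies
\begin{equation}\label{lin}
\psi_t=-aA\psi,\qquad a=\int_0^1m\big(\sigma\rho_1+(1-\sigma)\rho_2\big)^{m-1}\dd\sigma.
\end{equation}
If both solutions are decreasing, $a$ is nondecreasing in $|x|$. This is the property that makes the next lemma applicable.

\begin{lem}\label{touch}
Let $\psi$ be radial with $|\psi|\le C(1+|x|^{-N})$. Let $a>0$ be radial and nondecreasing. Put $w=-aA\psi$, computed pointwise.
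\begin{enumerate}
\item Let $\psi$ be $C^5$ and $a$ be $C^1$ near $\{0<|x|\le R_0\}$, with $A\psi\in L^1(B_{R_0})$. Assume that $\bar\psi$ is nonincreasing on $(0,R_0]$, that $\bar\psi\le0$ on $[R_0,\infty)$, and that $\bar\psi(R_0)=\bar\psi'(R_0)=0$. Then
\[
P_w(R_0)\ge0\ge E_w(R_0),
\]
and both inequalities are strict unless $\psi\equiv0$.
\item Let $\psi$ and $a$ be smooth near $0$. Assume that $\bar\psi\le\psi(0)$ and $\Delta\psi(0)=0$. Then $w(0)<0$ and $\Delta w(0)<0$, unless $\psi$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The assumptions on the two sides of $R_0$ force $\bar\psi''(R_0)=0$. For $r<R_0$, split \eqref{fact} at $R_0$ and integrate by parts twice in the outer part. With $k_r(R)=R^{-N}(R^2-r^2)^{-\theta}$, this gives $A\psi=\delta_1+\delta_2$, where
\[
\delta_1(r)=c\int_r^{R_0}(R^NP_\psi)'\,k_r\dd R,\qquad\delta_2(r)=c\int_{R_0}^\infty(-\bar\psi)\,(\Delta_nk_r)\,R^{N+1}\dd R.
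\]
This form involves no derivative of $\bar\psi$ beyond $R_0$, so by approximation it holds for all $\psi$ in the statement. Since $\bar\psi$ vanishes to third order at $R_0$, both terms are $C^1$ up to $R_0$, and $\delta_1=O((R_0-r)^{2-\theta})$. Put $w_i=-a\delta_i$.

The function $k_r$ is a series in the terms $r^{2j}R^{-N-2\theta-2j}$, with positive coefficients. Moreover $\Delta_nR^{-k}=k(k-N)R^{-k-2}>0$ for $k>N$. So $\delta_2$ is nonnegative and nondecreasing, and then so is $a\delta_2$. By the first formula in \eqref{avg}, $\bar w_2\le0$ and $\bar w_2'\le0$. Thus $P_{w_2}\ge0\ge E_{w_2}$ at $R_0$, strictly unless $\bar\psi=0$ on $(R_0,\infty)$.

For $\delta_1$, Fubini's theorem gives
\[
\int_r^{R_0}\delta_1\,\varrho^{d-1}\dd\varrho=c\int_r^{R_0}(R^NP_\psi)'(R)\left(\int_{r/R}^1\frac{\varrho^{d-1}\dd\varrho}{(1-\varrho^2)^\theta}\right)\dd R\le0.
\]
The sign follows by integration by parts, because $P_\psi\ge0$, $P_\psi(R_0)=0$, and the inner integral increases from $0$. Therefore $\int_0^{R_0}g\,\delta_1r^{d-1}\dd r\le0$ for every nonnegative increasing $g$ for which the integral converges.

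Extend $w_1$ by zero and differentiate the second formula in \eqref{avg} from the right at $R_0$. We obtain
\[
\bar w_1(R_0)=-c\int_0^{R_0}\frac{a\,\delta_1r^{d-1}\dd r}{(R_0^2-r^2)^\theta}\ge0,\qquad
E_{w_1}(R_0)=c\int_0^{R_0}\frac{a\,\delta_1r^{d-1}\dd r}{(R_0^2-r^2)^{1+\theta}}\le0.
\]
Hence also $P_{w_1}=N\bar w_1-E_{w_1}\ge0$. These inequalities are strict unless $\bar\psi=0$ on $(0,R_0)$. Adding the two contributions proves (1).

(2) Here $\psi(0)-\bar\psi=O(R^4)$, and the formula for $\delta_2$ becomes
\[
A\psi(0)=c\int_0^\infty\frac{\psi(0)-\bar\psi}{R^{1+2\theta}}\dd R,\qquad\Delta A\psi(0)=c'\int_0^\infty\frac{\psi(0)-\bar\psi}{R^{3+2\theta}}\dd R.
\]
Both numbers are positive unless $\psi$ is constant, and $\Delta a(0)\ge0$.
\end{proof}

\subsection{An invariant cone}
Let $\K$ be the set of radial functions $\psi$ for which there is no $R>0$ with
\[
P_\psi(R)<0<E_\psi(R).
\]
It is invariant under dilations and closed under $C^1_{\rm loc}$ convergence of the averages. If $\psi\in\K$, then $P_\psi\ge0$ wherever $\bar\psi\ge0$, and $E_\psi\le0$ wherever $\bar\psi\le0$. So $\{\bar\psi>0\}$ is an initial interval, on which $\bar\psi$ is nonincreasing. Likewise $\{\bar\psi<0\}$ is a final interval, on which $R^N\bar\psi$ is nonincreasing. In particular, $\bar\psi$ changes sign at most once, from $+$ to $-$.

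Suppose that $\psi\in\K$ and $P_\psi(R_0)\le0\le E_\psi(R_0)$. Then one of these two numbers is zero. If $P_\psi(R_0)=0$, subtract a nonnegative constant from $\psi$ so that the average vanishes at $R_0$. If $E_\psi(R_0)=0$, add a nonnegative multiple of $|x|^{-N}$ instead. The new function satisfies the assumptions of Lemma~\ref{touch}(1), and $w$ is unchanged. Therefore
\begin{equation}\label{key}
\psi\in\K\ \text{ and }\ P_\psi(R_0)\le0\le E_\psi(R_0)\quad\Longrightarrow\quad P_w(R_0)\ge0\ge E_w(R_0).
\end{equation}
The inequalities are strict unless $\psi$ is a linear combination of $1$ and $|x|^{-N}$.

\begin{prop}[Sturm principle]\label{sturm}
Let $u_1$ be a decreasing solution in $\R^d$ or in a ball, and let $u_2$ be a decreasing solution in $\R^d$. If $\psi=U_1-U_2$ belongs to $\K$ at time $t_0$ (with $t_0>0$ in the ball), then it does so at all later times.

If both are solutions in $\R^d$, then at each time $t>t_0$ before either extinction, with $\psi(t)\not\equiv0$,
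\begin{equation}\label{strict}
\big(P_\psi(R)>0\ \text{ or }\ E_\psi(R)<0\big)\ \text{ for all }R>0,\qquad\text{and}\qquad\big(\psi(0)<0\ \text{ or }\ \Delta\psi(0)<0\big).
\end{equation}
\end{prop}

\begin{proof}
Since $U_1\in\K$ and $-U_2\in\K$, it suffices to work on a compact time interval before either solution vanishes. There $P_\psi$ and $E_\psi$ are continuous in $(R,t)$. This is true also at $t=0$, because each $\bar U_i$ is a concave function of $R^{-N}$ by \eqref{EP}.

Put $\psi^\eps=\psi+\eps e^t(|x|^{-N}-1)$, so that
\[
P_{\psi^\eps}=P_\psi+c\eps e^tR^{-N},\qquad E_{\psi^\eps}=E_\psi-N\eps e^t.
\]
Consider the closed condition $P_{\psi^\eps}\le0\le E_{\psi^\eps}$. It fails for all $R$ at $t=t_0$. Uniformly in time, it fails for small $R$ and for large $R$. In the ball it fails for all $R$ close to $1$ or larger, by \eqref{ball}.

If it ever holds, there is therefore a first time and a radius $R_0$ at which it does. At that time $\psi^\eps\in\K$, so \eqref{lin} and \eqref{key} give $\partial_tP_{\psi^\eps}>0>\partial_tE_{\psi^\eps}$ at $R_0$. The condition then held slightly earlier, a contradiction. Letting $\eps\to0$ proves the invariance.

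If the first part of \eqref{strict} failed, the strict form of \eqref{key} would show in the same way that $\psi\notin\K$ slightly earlier. If the second part failed, then $\bar\psi\le\psi(0)$ and $\Delta\psi(0)=0$. By Lemma~\ref{touch}(2), $\psi(0)>0$ and $\Delta\psi(0)>0$ slightly earlier, which is again incompatible with $\psi\in\K$.
\end{proof}

Any two solutions can be ordered by a dilation.

\begin{lem}\label{order}
Let $u_1,u_2$ be as in Proposition~\ref{sturm}, each taken at a positive time before its extinction. Then $U_1-(U_2)_\mu\in\K$ for all small $\mu$, locally uniformly with respect to the two times. If both are solutions in $\R^d$, then $U_1-(U_2)_\mu\notin\K$ for all large $\mu$.
\end{lem}

\begin{proof}
In $\R^d$, compare $(U_i)_\mu$ with $U_k$ for large $\mu$, where $\{i,k\}=\{1,2\}$. By \eqref{size}, the former has the strictly larger $P$ for $R\le\mu^{\gamma/N-1}$, and the strictly smaller $E$ for $R\ge\mu^{\gamma/N-1}$. Both claims follow by dilation invariance.

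In the ball, \eqref{ball} gives $P_{U_1}\ge cR^2$ for $R<1$ and $E_{U_1}\le0$ for $R>1$. On the other hand, $P_{(U_2)_\mu}\le C\mu^{\gamma+2}R^2$ and $E_{(U_2)_\mu}>0$.
\end{proof}

\begin{lem}\label{times}
Let $u_1,u_2$ be decreasing solutions in $\R^d$, with extinction times $T_1,T_2>t_0>0$. Suppose that $\psi=U_1-U_2\in\K$ at time $t_0$.
\begin{enumerate}
\item If $\psi(0,t_0)\le0$, then $T_1\le T_2$.
\item If $\M_1(t_0)\ge\M_2(t_0)$, then $T_1\ge T_2$.
\item If in addition to the assumption of \textup{(2)}, \eqref{strict} holds at $t_0$, then $T_1>T_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Here $\bar\psi\le0$, so $E_\psi\le0$, and $\psi\le0$ by \eqref{inv}. Apply Lemma~\ref{comp}.

(2) At a later time with $\M_1<\M_2$, we have $\bar\psi<0$, and hence $E_\psi\le0$, for large $R$. If both masses are differentiable at that time, Lemma~\ref{bounds} and \eqref{EP} give $|\M_1'|\le|\M_2'|$, that is, $(\M_1-\M_2)'\ge0$. So $\M_1-\M_2$ never becomes negative.

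(3) The assumption on the masses excludes a negative part of $\bar\psi$. Then \eqref{strict} gives $P_\psi>0$ on $(0,\infty)$ and $\Delta\psi(0)<0$. Fix $k\in(\gamma,N)$ and put $\tilde U(x)=\nu^kU_2(\nu x,t_0)$, with $\nu>1$. By scaling, the solution starting from $\tilde U$ at time $t_0$ vanishes strictly later than $T_2$, and its initial mass is $\nu^{k-N}\M_2<\M_1$.

By \eqref{EP} and \eqref{size}, $R^kP_{U_2}$ is decreasing for large $R$, so $P_{\tilde U}\le P_{U_2}$ there. For bounded $R$ we have $P_\psi\ge cR^2$ and $|P_{\tilde U}-P_{U_2}|\le C(\nu-1)R^2$. Thus $P_{U_1}\ge P_{\tilde U}$ everywhere if $\nu$ is close to $1$, and (2) applies to $U_1$ and $\tilde U$.
\end{proof}

\section{Rigidity of blow-up limits}\label{S5}

\begin{prop}\label{rigid}
Let $u_1,u_2$ be as in Proposition~\ref{sturm}, with the same extinction time $T$. There is a number $\mu_*$, depending only on $u_1$ and $u_2$, with the following property. If a sequence $(t_j,\ell_j)$ is tight for both solutions, then $0<\mu_*<\infty$, and any two limits taken along the same subsequence satisfy
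\[
U_1^\infty=(U_2^\infty)_{\mu_*}.
\]
\end{prop}

\begin{proof}
Let $\mathcal S$ be the set of $\mu>0$ such that $U_1-(U_2)_\mu\in\K$ at some time in $(0,T)$, and hence at all later times. It is nonempty by Lemma~\ref{order}. Put $\mu_*=\sup\mathcal S$.

For $\mu\in\mathcal S$, the limits satisfy $U_1^\infty-(U_2^\infty)_\mu\in\K$ for all $\tau\in(0,1)$. Lemma~\ref{order} then shows that $\mu_*<\infty$. Since $\K$ is closed, $\psi=U_1^\infty-(U_2^\infty)_{\mu_*}$ belongs to $\K$ for all $\tau\in(0,1)$. Let $\M_1,\M_2$ be the masses of its two terms.

Suppose that $\psi\not\equiv0$ at some time. Both terms have extinction time $1$, so Lemma~\ref{times}(3) gives $\M_1<\M_2$ at that time. Both masses are locally Lipschitz and vanish at $\tau=1$. There is therefore a time $\tau\in(0,1)$ at which they are differentiable and
\[
|\M_1'(\tau)|<|\M_2'(\tau)|.
\]
Then $\psi(\tau)\not\equiv0$, so \eqref{strict} holds at time $\tau$.

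Consider $\psi^j=U_1^j-(U_2^j)_\mu$ at time $\tau$, with $j$ large and $\mu$ close to $\mu_*$. By Lemma~\ref{limits}, there is $R_1$, independent of $j$ and $\mu$, such that $u_1^j\le(u_2^j)_\mu$ for $|y|\ge R_1$. By \eqref{EP} and \eqref{ball}, $E_{\psi^j}\le0$ for $R\ge R_1$. For $R\le R_1$, the open conditions \eqref{strict} and convergence in $C^2_{\rm loc}$ give $P_{\psi^j}>0$ or $E_{\psi^j}<0$. So $\psi^j\in\K$, and $\mathcal S$ contains numbers larger than $\mu_*$. This is a contradiction.
\end{proof}

\section{Construction of the self-similar solution}\label{S6}

By Proposition~\ref{rigid}, it will be enough to find one solution with a tight sequence. The obstruction is that a solution could stay close to $S_T$ over a growing range of scales. We show that such a range must shrink.

\subsection{Fronts near the singular solution}
In this subsection $S=S_1$.

\begin{lem}\label{fronts}
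There are constants $c_-<c_+$, $t_1\in(0,1)$ and $C$ such that the following holds for radial solutions in $\R^d$ and all $t\in[t_1,1)$.
\begin{enumerate}
\item Let $u$ be decreasing. Suppose that at time $0$ one has $P_U<P_S$ everywhere and $P_U\le P_S/2$ for $R\le1$. Then $U(0,t)\le C(1-t)^{\omega-\gamma c_-}$.
\item Suppose that at time $0$ one has $U\le S$ everywhere and $U\le S/2$ for $|x|\ge1$. Then $U(x,t)\le C(1-t)^{\omega+(N-\gamma)c_+}|x|^{-N}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $z=\log|x|$ and $s=-\log(1-t)$. The singular integral formula for $A$ gives
\[
A\big(|x|^{-\gamma}g(z)\big)=\big(g-(p-1)\LL g\big)A|x|^{-\gamma},
\]
where
\[
\LL g(z)=c_*g'(z)+\int_\R\big(g(z+y)-g(z)-yg'(z)\big)J(y)\dd y.
\]
Here $c_*\in\R$, and $J>0$ is of order $|y|^{-1-2\theta}$ near $0$ and decays exponentially.

\emph{Step 1: a bump.} Let $\varphi(z)=(1-\kappa^2z^2)_+^8$. We claim that, for small $\kappa$,
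\begin{equation}\label{bump}
\LL\varphi-c\varphi'+\varphi>0\quad\text{on }\operatorname{supp}\varphi
\end{equation}
when $c=c_*$. If $|\kappa z|\le2/3$, then $\varphi$ is bounded below and the integral is $O(\kappa^2)$. If $2/3\le|\kappa z|\le1$, the integrand is nonnegative for $|y|\le1/(3\kappa)$, by convexity of $\varphi$. The inward jumps with $1\le|y|\le2$ contribute at least a constant times $\kappa^8$, and the jumps with $|y|>1/(3\kappa)$ contribute an exponentially small amount. This proves the claim. By continuity, \eqref{bump} also holds for $c=c_\pm$, with some $c_-<c_*<c_+$.

\emph{Step 2: barriers.} For $\tilde\varphi\in C_b^7(\R)$ and small $\eps$, put
\[
B=S\big(1-\eps\tilde\varphi(z+cs-z_0)\big).
\]
Then $AB$ is positive and decreasing. Since $\omega(1-m)=1$,
\begin{equation}\label{res}
B_t+(AB)^m=\frac{S}{1-t}\Big(\eps\big(\LL\tilde\varphi-c\tilde\varphi'+\tilde\varphi\big)+O(\eps^2)\Big),
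\end{equation}
where the error is bounded in $C^1(\R)$.

For (2), take $\tilde\varphi=\varphi$, $c=c_+$ and any $z_0\ge1/\kappa$. We have $U\le S$ at all times. So $U-B$ can be positive only on the support of the bump, where \eqref{res} is positive. As in Lemma~\ref{comp}, $U\le B$. Varying $z_0$, we get
\begin{equation}\label{out}
U\le(1-\eps)S\qquad\text{for }|x|\ge e^{1/\kappa}(1-t)^{c_+}.
\end{equation}

For (1), consider the map $\Pi:g\mapsto P_{Sg}/P_S$. It is bounded from $C_b^1$ to $L^\infty$. By \eqref{mult}, it is a Fourier multiplier in $z$ with bounded inverse, so it commutes with $\LL$. Take $\tilde\varphi=\Pi^{-1}\varphi\in H^8(\R)$, $c=c_-$ and any $z_0\le-1/\kappa$. Then $P_B=P_S(1-\eps\varphi)$, and $P_{B_t+(AB)^m}>0$ on the support of the bump.

First, $P_U<P_S$ persists. Indeed, it holds for small and large $R$, locally uniformly in time. At a first contact, $\bar S-\bar U$ is nonincreasing, and Lemma~\ref{touch}(1), applied to $S-U$ minus a constant, gives $\partial_t(P_S-P_U)>0$. This is impossible. A first contact of $P_U$ with $P_B$ must therefore lie in the support of the bump, and the same argument excludes it. Varying $z_0$, we get
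\begin{equation}\label{in}
P_U\le(1-\eps)P_S\qquad\text{for }R\le R(t):=e^{-1/\kappa}(1-t)^{c_-}.
\end{equation}

\emph{Step 3: local extinction.} Define $t_1$ by $t_1^\omega=1-\eps/2$. Given $t\in[0,1)$, put $T'=t+t_1(1-t)$. At time $t$ we have $(1-\eps)S<S_{T'}$, and $1-T'$ is a fixed multiple of $1-t$.

In case (2), \eqref{out} gives $U\le S_{T'}+C(1-t)^{\omega+(N-\gamma)c_+}|x|^{-N}$ at time $t$. Lemma~\ref{comp} gives the claim at time $T'$.

In case (1), consider the datum $(\rho-\rho(R(t)))_+$ at time $t$. By \eqref{EP} and \eqref{in}, its potential satisfies $P<P_{S_{T'}}$ everywhere. This inequality persists, so the corresponding solution vanishes by time $T'$. Moreover $P_U<P_S$ implies $\bar U\le\bar S$, and hence $\rho\le CAS$. So the discarded part of $\rho$ has potential at most $CS(R(t),t)$. Lemma~\ref{comp} gives $U(0,T')\le CS(R(t),t)$, which is the claim.
\end{proof}

\subsection{A solution with a tight sequence}
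Let $u$ be the solution in $\R^d$ with $\rho^0=\jb x^{-d-2}$, and let $T$ be its extinction time. Put
\[
Z=\gamma U+x\cdot\nabla U,\qquad Y=U+(1-m)tu.
\]

\begin{lem}\label{special}
For $0<t<T$, the ratio $\bar Z/\bar Y$ is nonincreasing in $R$. Moreover, $u$ has a tight sequence.
\end{lem}

\begin{proof}
\emph{Step 1: monotonicity.} By \eqref{EP}, $\bar U(R,0)=c\jb R^{-N}$, so $P_U/E_U=R^2$ at $t=0$. Hence, for all $\mu>1$ and $\kappa>0$,
\[
U_\mu(x,t)-\kappa U(x,\kappa^{m-1}t)\in\K
\]
at $t=0$, and then at all times. Take $\kappa=1+k(\mu-1)$ and let $\mu\downarrow1$. For every real $k$, we find that $\bar Z-k\bar Y$ never changes sign from $-$ to $+$. This is the first claim.

\emph{Step 2: the range of scales.} Let $v(z,t)=\bar U/\bar S_T$, where $z=\log R$. It is bounded by \eqref{univ}, and it tends to $0$ as $z\to\pm\infty$. Put $c_0=2^{-\omega}S_T/\bar S_T$ and $T'=(t+T)/2$. Since $U\le\bar U$, we have $U\le S_{T'}$ wherever $v\le c_0$. So the set $\{v\ge c_0\}$ is not empty. Let $z_-(t)$ and $z_+(t)$ be its minimum and maximum, and put $D=z_+-z_-$.

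Define two lengths $\ell(t)$ and $L(t)$ by
\[
U(0,t)=(T-t)^\omega\ell^{-\gamma},\qquad\M(t)=(T-t)^\omega L^{N-\gamma}.
\]
Since $v(z_\pm)=c_0$, we have $\ell\le Ce^{z_-}$ and $L\ge ce^{z_+}$. Conversely, at time $t$,
\[
U\le S_{T'}+C(T-t)^\omega\min\big(e^{-\gamma z_-},\ e^{(N-\gamma)z_+}|x|^{-N}\big).
\]
Apply Lemma~\ref{comp} to each of the two bounds. If $D$ stays bounded along a sequence of times tending to $T$, the corresponding times $T'$ and lengths $e^{z_-}$ form a tight sequence. We therefore assume that $D(t)\to\infty$, and seek a contradiction.

\emph{Step 3: the solution is almost below $S_T$.} We have $v_z=\bar Z/\bar S_T$. For $t\ge T/2$, (F2) and \eqref{univ} give
\[
cv\le(T-t)\bar Y/\bar S_T\le C.
\]
Suppose that $\bar Z/\bar Y=-\kappa(T-t)<0$ at some $z\le z_+-D/4$. By Step 1, $v_z\le-c\kappa v$ on $[z,z_+]$. Since $v(z_+)=c_0$, this forces $\kappa\le C/D$. The other side is symmetric, so
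\begin{equation}\label{slope}
v_z\ge-C/D\ \text{ for }z\le z_+-D/4,\qquad v_z\le C/D\ \text{ for }z\ge z_-+D/4.
\end{equation}

We claim that $\sup_zv\le1+o(1)$ as $t\to T$. Otherwise \eqref{slope} gives, along a sequence of times, intervals of length tending to infinity on which $v$ converges to a constant $\vartheta>1$. Rescale so that $T-t=1$ and these intervals are centred at $z=0$. A subsequence of the rescaled potentials converges locally uniformly away from the origin, and the limit is $\vartheta S_T$ because the averaging is injective. Hence, for some $T''>T$,
\[
U\ge S_{T''}-o(1)\big(1+|x|^{-N}\big).
\]
By Lemma~\ref{comp}, $U$ does not vanish at time $T$. This proves the claim.

Now $P_U/P_{S_T}=v-v_z/\gamma$ and $E_U/E_{S_T}=v+v_z/(N-\gamma)$. Put $R_0=e^{(z_-+z_+)/2}$. There is $\delta(t)\to0$ such that
\begin{equation}\label{below}
P_U<(1+\delta)P_{S_T}\ \text{ for }R\le R_0,\qquad E_U\le(1+\delta)E_{S_T}\ \text{ for }R\ge R_0.
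\end{equation}

\emph{Step 4: the range shrinks.} Fix $\tau\in[t_1,1)$. Let $t$ be close to $T$, and put $t'=t+\tau(T-t)$.

Rescale so that $T-t=1$ and $\ell(t)=1$. Then $R_0\to\infty$. By \eqref{EP} and \eqref{below}, the datum $(1+\delta)^{-1}(\rho-\rho(R_0))_+$ satisfies $P<P_S$ everywhere. Also $P\le N$, so after a fixed dilation Lemma~\ref{fronts}(1) applies. The potential of this datum differs from $U$ by at most $\delta+CR_0^{-\gamma}=o(1)$. By Lemma~\ref{comp},
\[
\ell(t')\ge c(1-\tau)^{c_-}\ell(t).
\]

Rescale instead so that $T-t=1$ and $L(t)=1$. Then $R_0\to0$. By \eqref{EP} and \eqref{below}, the datum $(1+\delta)^{-1}\rho\mathbf 1_{\{|x|>R_0\}}$ satisfies $E\le E_S$ everywhere. Its potential is therefore below $S$, by \eqref{inv}. It is also below $C|x|^{-N}$, so after a fixed dilation Lemma~\ref{fronts}(2) applies. This potential differs from $U$ by at most $C(\delta+R_0^{N-\gamma})|x|^{-N}$. Hence
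\[
L(t')\le C(1-\tau)^{c_+}L(t).
\]

The constants do not depend on $\tau$, and $c_-<c_+$. For a suitable $\tau$, the ratio $L/\ell$ is thus halved between $t$ and $t'$, for all $t$ close to $T$. This contradicts $L/\ell\ge ce^D\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}, existence]
Let $U^\infty$ be a limit along the tight sequence of Lemma~\ref{special}. For $0<\sigma<1$, the function $\sigma^{-\omega}U(x,T-\sigma(T-t))$ is another potential with extinction time $T$, and the same sequence is tight for it. By Proposition~\ref{rigid},
\[
\sigma^{-\omega}U^\infty\big(y,1-\sigma(1-\tau)\big)=(U^\infty)_{\mu(\sigma)}(y,\tau).
\]
Evaluating at $y=0$ shows that $\mu$ is continuous and multiplicative. So $\mu(\sigma)=\sigma^{-\beta}$ for some real $\beta$, and $u^\infty$ is self-similar. After a dilation, $u^\infty=\su_{1,1}$ with $f(0)=1$. Smoothness and the behaviour at infinity follow from Lemma~\ref{bounds}.

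Put $F=f^p$ and $V=IF$. From now on, $Z=\gamma V+y\cdot\nabla V$. Then \eqref{pot} reads
\begin{equation}\label{prof}
f=\omega V-\beta Z=(\alpha+1)V-\beta\,y\cdot\nabla V.
\end{equation}
Let $\zeta=AZ=p\gamma F+y\cdot\nabla F$. Put $a_1=N/2-\gamma$ and $a_2=p(d/q-\gamma)$, so that $a_2-a_1=N/2-d/q>0$. Integration by parts gives
\[
\int V\zeta=\int FZ=-a_1\int FV,\qquad\int f\zeta=-a_2\int f^q.
\]
Multiply \eqref{prof} by $F$ and by $\zeta$, integrate, and combine the two identities. The result is
\[
\beta\Big(\int Z\zeta-a_1^2\int FV\Big)=(a_2-a_1)\int f^q>0.
\]
The bracket is nonnegative, by the Cauchy--Schwarz inequality for the positive form defined by $I$. So $\beta>0$. Finally, applying $A$ to \eqref{prof} gives $Af=p\alpha F-\beta y\cdot\nabla F$. At the maximum point $y=0$ this yields $\alpha>0$, that is, $\beta<1/(2\theta)$.
\end{proof}

\section{Proof of convergence}\label{S7}

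Let $\sU_{T,\lambda}$ be the potential of $\su_{T,\lambda}$, and write $T=t_*$.

\subsection{Reduction to two bounds}

\begin{lem}\label{reduce}
The conclusion of Theorem~\ref{T2} holds if, for $t$ close to $T$,
\begin{equation}\label{two}
U(0,t)\le C(T-t)^{\alpha+1},\qquad\M(t)\le C(T-t)^{\alpha+1+\beta N}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{univ} and \eqref{two}, every sequence $t_j\uparrow T$, with $\ell_j=(T-t_j)^\beta$, is tight for both $u$ and $\su_{T,1}$. By Proposition~\ref{rigid}, all limits of $u$ are equal to $\su_{1,\lambda}$, for a single $\lambda$. Fix $k\in(d,Np)$ and put $y=x/(T-t)^\beta$. Lemma~\ref{limits} gives
\[
|\rho-\su_{T,\lambda}^p|\le o(1)(T-t)^{p\alpha}\jb y^{-k}\quad\text{in }\R^d.
\]
Therefore $I\rho=(1+o(1))\sU_{T,\lambda}$, uniformly.

In the ball, the Green function is \cite{BGR}
\[
G(x,z)=c_{d,\theta}|x-z|^{-N}\,\mathcal I\Big(\frac{(1-|x|^2)(1-|z|^2)}{|x-z|^2}\Big).
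\]
As $z\to0$, the last factor is $(1+o(1))\chi(x)$, uniformly in $x$. Since $G1\le C\chi$, the region $|z|>\eps$ contributes at most $C_\eps(T-t)^{p\alpha+\beta k}\chi$ to $G\rho$ and to $\chi I\rho$. This is negligible, because $\sU_{T,\lambda}\ge c(T-t)^{p\alpha+\beta d}$ in the ball.

In both cases, then, $U=(1+o(1))\chi\sU_{T,\lambda}$ uniformly. We also have $\sU_{T,\lambda}\asymp(T-t)\su_{T,\lambda}$ and $|\partial_t\su_{T,\lambda}|\le C\su_{T,\lambda}/(T-t)$. Apply \eqref{BC} with $h=\eps(T-t)$, and let first $t\to T$ and then $\eps\to0$.
\end{proof}

\subsection{The whole space}

\begin{proof}[Proof of Theorem~\ref{T2} in $\R^d$]
By Lemma~\ref{order}, there are $\lambda_1,\lambda_2>0$ such that, for all small $h>0$,
\[
\sU_{T+h,\lambda_1}-U\in\K,\qquad U-\sU_{T+h,\lambda_2}\in\K
\]
at time $T/2$, and hence at all later times. The extinction times $T$ and $T+h$ are strictly ordered. So Lemma~\ref{times}(1) gives $U(0,t)<\sU_{T+h,\lambda_1}(0,t)$, and Lemma~\ref{times}(2) shows that $\M(t)$ is smaller than the mass of $\su_{T+h,\lambda_2}$. Letting $h\to0$ gives \eqref{two}.
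\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}, uniqueness]
Any other self-similar solution in the stated class is decreasing and has extinction time $1$. By what we have just proved, it converges in relative error to some $\su_{1,\lambda}$. Comparing the values at the origin shows that the exponents agree and that $\lambda=1$. The profiles then agree as well.
\end{proof}

\subsection{A barrier for the ball}
The exterior condition speeds up concentration, so $\su_{T,\lambda}$ is a barrier on one side only. For the other side we perturb it. For radial functions define
\[
[\varphi,\psi]=E_\varphi P_\psi-P_\varphi E_\psi=NR\,\bar\psi^2\,(\bar\varphi/\bar\psi)'.
\]
Below, $y$ also denotes the radius. Put $e=Np-2\theta$, so that $e>d$.

\begin{lem}\label{profile}
One has $P_f\asymp y^2\jb y^{-N-2}$ and $E_f\asymp E_V\asymp\jb y^{-e}$. There is $c_1>0$ such that
\begin{equation}\label{margin}
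\bar f\ge(\alpha+1+2c_1)\bar V,\qquad E_f\ge(\alpha+1+2c_1)E_V\qquad\text{for }y\ge1.
\end{equation}
Moreover, $[Z,f]\le-cy^2$ on each bounded interval.
\end{lem}

\begin{proof}
By \eqref{prof} and \eqref{EP},
\[
\bar f=(\alpha+1)\bar V+\beta P_V,\qquad E_f=(\alpha+1)E_V+\beta y^2F^\sharp.
\]
For $y\ge1$ we have $y^2F^\sharp\asymp y^{-e}$, by \eqref{EP}, \eqref{size} and $F\asymp\jb y^{-Np}$. This proves \eqref{margin} and the estimate on $E_f$.

The function $\su=\su_{1,1}$ solves $\su_t=-aA\su$, with $a=m\su^{1-p}$. If $\Delta f(0)=0$, then $\Delta\su(0,t)$ vanishes for all $t$, contrary to Lemma~\ref{touch}(2). So $\Delta f(0)<0$. With $P_f=N\bar f-E_f$ for large $y$, this gives the estimate on $P_f$.

Passing to the limit in Lemma~\ref{special} shows that $\bar Z/\bar f$ is nonincreasing. Let $Z(x,t)=\gamma\sU_{1,1}+x\cdot\nabla\sU_{1,1}$, which solves the same linear equation as $\su$. Suppose that $\partial_R(\bar Z/\bar\su)$ vanishes at a point with $R>0$, and let $k$ be the value of the ratio there. Then $\psi=Z-k\su$ satisfies the assumptions of Lemma~\ref{touch}(1). It is not zero, because $Z$ changes sign. So $[w,\su]<0$ at that point, which means that $\partial_t\partial_R(\bar Z/\bar\su)<0$. This is impossible, since $\partial_R(\bar Z/\bar\su)\le0$ at all times. In the same way, Lemma~\ref{touch}(2) gives $(\bar Z/\bar f)''(0)<0$.
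\end{proof}

Fix a smooth decreasing function $\xi\not\equiv0$ supported in $B_1$, and put $\Xi=I\xi$. Choose
\[
0<\delta_1<\min(N,c_1/\beta),\qquad0<\delta<\delta_1(1-d/e).
\]
Given $\kappa,\ell_0,\sigma_0>0$, define $\ell=\ell(\sigma)$ for $0<\sigma\le\sigma_0$ by
\[
\sigma\ell'/\ell=b:=\beta+\kappa\ell^\delta,\qquad\ell(\sigma_0)=\ell_0.
\]
Then $\ell\asymp\ell_0(\sigma/\sigma_0)^\beta$, because $\ell^\delta$ is integrable with respect to $\mathrm d\ell/\ell$ near $0$. With $\eps=\ell^\delta$, $\eta=\ell^{\delta_1}$ and $y=x/\ell$, put
\[
B(x,\sigma)=\sigma^\omega\ell^{-\gamma}\big(V(y)+\eps\Xi(y)-\eta\big).
\]
The function $AB$ is positive and decreasing. Direct computation gives
\[
(AB)^m=\sigma^{\omega-1}\ell^{-\gamma}(f+\eps g),\qquad B_\sigma=\sigma^{\omega-1}\ell^{-\gamma}\hat f,\qquad\hat f=f-\kappa\eps Z+\eps W-c_\ell\eta,
\]
where
\[
g=\frac{(F+\eps\xi)^m-f}\eps,\qquad W=(\omega-b\gamma+b\delta)\Xi-b\,y\cdot\nabla\Xi,\qquad c_\ell=\alpha+1+\beta\delta_1+O(\kappa\eps).
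\]
Both $g$ and $AW$ are smooth and supported in $B_1$. As long as $\kappa\eps\le1$, they are uniformly bounded with their derivatives, and $g\ge0$ with $\int g\ge c$.

\begin{lem}\label{barrier}
Let $C_0>0$. For $\kappa$ large and then $\ell_0$ small, the following holds for all $\sigma_0$ and all $\sigma\le\sigma_0$.
\begin{enumerate}
\item $P_{B_\sigma}>0$ for $R>0$, and $\bar B_\sigma>0$ wherever $\bar B>0$.
\item At every $R\ge0$ where $E_B\ge-C_0\sigma^\omega\ell^{N-\gamma}$, one has
\[
y\le C\eta^{-1/e},\qquad\bar B\ge\sigma^\omega\ell^{-\gamma}\eta,\qquad E_{B_\sigma}>0,\qquad R^{-2}\big[(AB)^m,B_\sigma\big]<0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{prof}, $\beta Z=\omega V-f$. So Lemma~\ref{profile} gives
\[
|P_Z|+|P_W|\le CP_f,\qquad|E_Z|+|E_W|\le CE_V,\qquad|\bar Z|+|\bar W|\le C\bar V.
\]
Thus $P_{\hat f}\asymp P_f$ when $\kappa\eps$ is small. The sign of $\bar B_\sigma$ is clear for $y\le1$. For $y\ge1$ it follows from \eqref{margin} and $\beta\delta_1<c_1$. This proves (1).

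For $y\ge1$ we have $E_\Xi=E_W=0$, so the assumption in (2) reads $E_V\ge N\eta-C_0\ell^N=N\eta(1-o(1))$. This gives $y\le C\eta^{-1/e}$. Since $e>N$, it follows that $\bar V\ge2\eta$. By \eqref{margin}, it also gives $E_{\hat f}>0$. For $y\le1$ these three claims are clear.

It remains to estimate
\[
[f+\eps g,\hat f]=\kappa\eps[Z,f]+\eps[f,W]+Nc_\ell\eta P_f+\eps[g,\hat f].
\]
For $y\ge2$, the second formula in \eqref{avg} gives $P_g\ge0$ and $E_g\le-cy^{-d}$. Since $[Z,f]\le0$ and $E_{\hat f}>0$, we get
\[
[f+\eps g,\hat f]\le P_f\big(C\eps y^{-e}+C\eta-c\eps y^{-d}\big).
\]
We have $e>d$ and $\eta y^d\le C\eta^{1-d/e}=o(\eps)$. So the right-hand side is negative for $y\ge y_0$, where $y_0$ does not depend on $\kappa$. For $y\le y_0$, Lemma~\ref{profile} gives $[f+\eps g,\hat f]\le\eps y^2(C-c\kappa)$, which is negative for large $\kappa$.
\end{proof}

\subsection{The ball}

\begin{proof}[Proof of Theorem~\ref{T2} in the ball]
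We prove \eqref{two}. Put $t_0=T/2$.

\emph{Step 1: the mass.} By Lemma~\ref{order} and Proposition~\ref{sturm}, there is $\lambda$ such that $U-\sU_{T',\lambda}\in\K$ for all $t\ge t_0$ and all $T'\in[T,2T]$. Let $t$ be close to $T$, and take $T'=t+C_1(T-t)$. If $C_1$ is large, \eqref{univ} gives $\bar U<\bar\sU_{T',\lambda}$ at $R=\lambda(T'-t)^\beta$. This inequality then holds at all larger radii. Since $\rho$ is decreasing,
\[
\M(t)\le C\bar U(\tfrac12,t)\le C(T-t)^{\alpha+1+\beta N}.
\]

\emph{Step 2: the effect of the exterior condition.} We claim that
\begin{equation}\label{Elow}
E_U(R)\ge-CR^N\bar U(R)\qquad\text{for small }R,
\end{equation}
with $C$ and the range of $R$ depending only on $d$ and $\theta$. Split $\rho=\rho'+\rho''$, where $\rho'=\rho\mathbf 1_{B_{KR}}$. The function $G\rho''$ is nonnegative and $A$-harmonic in $B_{KR}$. So $R|\nabla G\rho''|\le CK^{-1}G\rho''$ in $B_R$, by \cite{BKN}, and $E_{G\rho''}(R)\ge0$ for a fixed large $K$. Next, $G\rho'=I\rho'-I\nu$ as in Section~\ref{S4}, so $E_{G\rho'}(R)\ge-C\int\rho'$. Finally, $\int\rho'\le CR^N\bar U(R)$, because $G(x,z)\ge c|x-z|^{-N}$ in $B_{1/2}$. This proves \eqref{Elow}.

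\emph{Step 3: a level function.} We take $\ell_0$ small and then $\sigma_0$ large, both depending on $u(t_0)$. For $t_0\le t<T$, let
\[
\mathcal D_t=\{R\ge0:\ \bar U(R,t)\le\bar B(R,\sigma_0)\}.
\]
This set contains $0$, increases with $t$, and lies in $[0,C\ell_0^{1-\delta_1/N}]$. By Lemma~\ref{barrier}(1), for $R\in\mathcal D_t$ there is a unique $\Sigma(R,t)\in(0,\sigma_0]$ with
\[
\bar B(R,\Sigma)=\bar U(R,t).
\]
For $R\notin\mathcal D_t$, we have $\bar B(R,\sigma)<\bar U(R,t)$ for all $\sigma$. The function $\Sigma_R/R$ is continuous up to $R=0$, and we claim that it is positive.

Consider a point where $\Sigma_R/R\le0$. With $\sigma=\Sigma$, we have $P_B\le P_U$ and $E_B\ge E_U$ there. By \eqref{Elow},
\[
E_B\ge-CR^N\bar B\ge-C_0\sigma^\omega\ell^{N-\gamma}.
\]
So Lemma~\ref{barrier}(2) applies at that point. In particular $\sigma^\omega\ell^{\delta_1-\gamma}\le\|U(t_0)\|_\infty$. For large $\sigma_0$ this excludes $\Sigma=\sigma_0$.

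Such a point does not exist at $t=t_0$. Indeed, $P_U/\bar U\le C_uR^2$ near the origin at that time, whereas $P_B/\bar B\ge cR^2/(\ell^2+R^2)$. This would give $\ell^2+R^2\ge c/C_u$, which is false for small $\ell_0$.

\emph{Step 4: no first contact.} Suppose that $\Sigma_R/R$ vanishes for the first time at $(R_0,t)$, and put $\sigma=\Sigma(R_0,t)<\sigma_0$. At this time $\Sigma$ is nondecreasing in $R$. Also $\mathcal D_t$ is an interval, because $\Sigma_R>0$ wherever $\Sigma=\sigma_0$. Let $\psi=B(\cdot,\sigma)-U(\cdot,t)$. Then $\bar\psi\le0$ for $R\ge R_0$, and $\bar\psi(R_0)=\bar\psi'(R_0)=0$. For $R<R_0$, Lemma~\ref{barrier}(1) gives
\[
\bar\psi'=\bar B_R(R,\sigma)-\bar B_R(R,\Sigma)-\bar B_\sigma(R,\Sigma)\,\Sigma_R\le0.
\]

As in \eqref{lin}, $w=u-(AB)^m$ equals $-aA\psi$, with $a$ nondecreasing. We apply Lemma~\ref{touch}, part (1) if $R_0>0$ and part (2) if $R_0=0$. Since $P_{B_\sigma}$ and $E_{B_\sigma}$ are nonnegative at $R_0$, it gives $R^{-2}[w,B_\sigma]\le0$ there. Now $\Sigma_t=-\bar u/\bar B_\sigma$, so at $(R_0,t)$ Lemma~\ref{barrier}(2) yields
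\[
\partial_t\Big(\frac{\Sigma_R}R\Big)=-\frac{[(AB)^m,B_\sigma]+[w,B_\sigma]}{NR^2\bar B_\sigma^2}>0.
\]
This is impossible at a first zero. The claim of Step 3 is proved.

\emph{Step 5: the value at the centre.} Put $\sigma=\Sigma(0,t)$. Since $\Sigma$ is increasing in $R$, we have $\bar U(R,t)\ge\bar B(R,\sigma)$ for all $R$. At $R=\ell(\sigma)$, this inequality and \eqref{univ} give $c\sigma^\omega\ell^{-\gamma}\le C(T-t)^\omega\ell^{-\gamma}$. So $\sigma\le C(T-t)$. Since $\ell\asymp\sigma^\beta$ and $\omega-\beta\gamma=\alpha+1$,
\[
U(0,t)=B(0,\sigma)\le C\sigma^{\alpha+1}\le C(T-t)^{\alpha+1}.
\]
Together with Step 1 this is \eqref{two}, and Lemma~\ref{reduce} completes the proof.
\end{proof}

\end{document}
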